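\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\Dtr}{D_{\mathrm{tr}}}
\newcommand{\DB}{D_{\mathrm{B}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\G}{\Gamma}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\hs}{\widehat{\sigma}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Agnostic Tomography of Free Fermions from Quantum Filtering}
\author{Claude}
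\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fermionic Gaussian states are the thermal states of quadratic Hamiltonians, together with their zero-temperature limits. The standard way to learn one is to estimate its correlation matrix. On $n$ modes, this can turn a modeling error of $\eps$ into an error of order $n\eps$. We ask for an efficient learner whose error does not grow with $n$. Among classes of mixed states, such a learner was previously known only for product states.

Our main result is a polynomial-time algorithm that receives copies of any state within trace distance $\eps$ of a fermionic Gaussian state and returns a Gaussian state within trace distance $O(\eps\log(1/\eps)/\log\log(1/\eps))$. It measures one copy at a time and assumes nothing about temperature, rank or locality. The error matches a known quantum statistical query lower bound up to a constant factor, which had not been achieved even for diagonal product states. We also give a constant-factor approximation in infidelity. The algorithm adapts the alternating refinement of means and covariances that Liu and Moitra used for the Mallows model. Because our statistics do not commute, we remove outliers coherently, before the state is measured.
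\end{abstract}

\section{Introduction}

\subsection{Background}

Fermionic Gaussian states, also called free-fermion states, are a basic model in condensed matter physics and quantum chemistry. They include Slater determinants, BCS states and the Gibbs states of all quadratic Hamiltonians. They can be highly entangled, yet $O(n^2)$ numbers describe such a state on $n$ modes. The problem of learning them can be posed in two ways.

\begin{enumerate}
\item[(1)] In \emph{realizable} tomography the unknown state is promised to be Gaussian. This problem has efficient algorithms \cite{AG,BMEL}, and its copy complexity is known up to constants \cite{CFG}.
\item[(2)] In \emph{agnostic} tomography \cite{BO,GIKL} the unknown state is arbitrary, and we want a Gaussian state that fits it almost as well as the best one. This is the relevant formulation when the particles interact or the device is noisy.
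\end{enumerate}

Hypothesis selection solves the second problem up to a constant factor with polynomially many copies, but it takes exponential time \cite{BO}. Efficient agnostic algorithms are known almost exclusively for classes of pure states. The exception is the work of Arulandu, Diakonikolas, Kane and Li \cite{ADKL}, who learn product mixed states by a reduction to classical robust statistics. They describe efficient agnostic tomography for classes of mixed states as a central open problem, and they point to thermal states of simple Hamiltonians as a basic case that existing methods do not reach. For non-interacting fermions the question reads:

\begin{quote}
\emph{If an unknown state is close to a thermal state of some quadratic Hamiltonian, can we find such a thermal state in polynomial time, with error independent of the size of the system?}
\end{quote}

\subsection{Our Results}

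We answer this question affirmatively. We identify $n$ modes with $n$ qubits by the Jordan--Wigner transformation. The Majorana operators $\gamma_1,\dots,\gamma_{2n}$ are then Pauli strings satisfying $\gamma_a\gamma_b+\gamma_b\gamma_a=2\delta_{ab}I$.

\begin{definition}[Fermionic Gaussian State]
A state is \emph{Gaussian} if it is proportional to $\exp(i\sum_{a,b}H_{ab}\gamma_a\gamma_b)$ for a real antisymmetric matrix $H$, or is a limit of such states.
\end{definition}

\begin{definition}[Distances]
The trace distance is $\Dtr(\rho,\sigma)=\frac12\norm{\rho-\sigma}_1$ and the fidelity is $F(\rho,\sigma)=\norm{\sqrt\rho\sqrt\sigma}_1^2$.
\end{definition}

Our algorithms describe their output by its correlation matrix (Section~\ref{sec:prelims}). Throughout, we write
\[
\ell(\eps)=\frac{\log(1/\eps)}{\log\log(1/\eps)}.
\]

\begin{theorem}[Main]\label{thm:main}
Let $0<\eps<0.01$, and let $\rho$ be any state on $n$ modes with $\Dtr(\rho,\sigma)\le\eps$ for some Gaussian state $\sigma$. There is a quantum algorithm that, given $\eps$ and $\poly(n/\eps)$ copies of $\rho$, runs in time $\poly(n/\eps)$ and with probability $0.99$ outputs a Gaussian state $\hs$ such that
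\[
\Dtr(\rho,\hs)\le O(\eps\,\ell(\eps)).
\]
The implied constant is universal, and the algorithm acts on one copy at a time.
\end{theorem}

For infidelity we lose only a constant factor.

\begin{theorem}\label{thm:fidelity}
Suppose instead that $1-F(\rho,\sigma)\le\eps$ for some Gaussian state $\sigma$. With the same resources and success probability, we can output a Gaussian state $\hs$ with $1-F(\rho,\hs)\le O(\eps)$. If $\sigma$ is promised to be pure, then $\hs$ can be taken to be pure.
\end{theorem}

The distance from $\rho$ to the class need not be known in advance (Section~\ref{sec:final}).

\subsection{Interpretation of Results}

\subsubsection{Trivial Regimes}

The algorithm of Bittel, Mele, Eisert and Leone \cite{BMEL} approximates the Gaussian state that has the same correlation matrix as $\rho$. By their perturbation bound this state has error $O(n\eps)$, so the problem is easy when $\eps\ll1/n$. The factor $n$ cannot be removed for this estimator. For
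\[
\rho=(1-\eps)|0^n\rangle\langle0^n|+\eps|1^n\rangle\langle1^n|
\]
it returns a state in which each mode is occupied independently with probability $\eps$, and this is at distance at least $1-\eps-(1-\eps)^n$ from $\rho$. Our guarantees remain meaningful when $\eps$ is a small constant and $n\to\infty$.

\subsubsection{Optimality and Scope}

Our algorithm uses $\rho$ only to estimate polynomially many bounded observables to inverse-polynomial accuracy. Among such \emph{quantum statistical query} algorithms, the error in Theorem~\ref{thm:main} is optimal up to a constant factor. This follows from a lower bound of \cite{ADKL} for binary product distributions, which embed as diagonal Gaussian states. The upper bound of \cite{ADKL} for that special case is $O(\eps\log(1/\eps))$, so we also close their $\log\log(1/\eps)$ gap in the statistical query model. Appendix~\ref{app:opt} gives the details.

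We have not optimized the polynomials or the constants. Our measurements use general quantum circuits rather than matchgates alone. Theorem~\ref{thm:fidelity} is a multiplicative guarantee, and we do not claim to approximate the best fidelity to arbitrary additive accuracy.

\subsection{Related Work}

Efficient robust estimation in high dimensions began with \cite{DKK,LRV}, and spectral filtering is due to \cite{DKK}. Our starting point is the work of Liu and Moitra \cite{LM} on robust voting rules. They find a parameter distance that controls total variation between Mallows models, and they bound the error in an estimated covariance by the error in the estimated parameter. They then improve the two estimates in turn. Related bootstrapping arguments appear in \cite{DKK} for classical Gaussians and in \cite{DKSS} for exponential families. For product distributions, \cite{ADKL} introduced a measure of distance between means that captures total variation even for very biased coordinates. Our norm, and the relaxation we use to search over it, are noncommutative counterparts of theirs.

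Agnostic tomography of pure states has been studied for stabilizer product states \cite{GIKL}, stabilizer states \cite{CGYZ}, product states \cite{BBK} and Slater determinants \cite{PZD}. The last of these papers lists fermionic Gaussian states as an open direction. Arulandu et al.\ \cite{ACC} treat pure \emph{bosonic} Gaussian states, and obtain a warm start by applying classical robust statistics to heterodyne outcomes. Fermionic Gaussianity of pure states can be tested with a number of copies independent of $n$ \cite{IOP,WL}, whereas testing mixed states takes exponentially many copies \cite{BMEL}. Upper bounds on the trace distance between Gaussian states appear in \cite{BMEL,KLSW}. Finally, our analysis of repeated filtering is close to the quantum union bounds of Sen \cite{Sen} and Gao \cite{Gao}.

\section{Technical Overview}

\subsection{Review: Filtering and Iterative Refinement}

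A classical filter looks for a direction in which the data have more variance than the model allows. If there is one, it discards points that are extreme in that direction. If there is none, the empirical mean is accurate. When the true covariance is known to accuracy $\delta$ and the tails are light, the resulting error is about $\sqrt{\eps\delta}+\widetilde O(\eps)$.

Now suppose, as in \cite{LM}, that knowing the mean to accuracy $\delta$ determines the covariance to accuracy $O(\delta)$. Then repeated filtering drives the error down to $\widetilde O(\eps)$. Free fermions invite this approach. The parameter is the mean of the quadratic observables $i\gamma_a\gamma_b$, and Wick's theorem gives their covariance in terms of that mean.

\subsection{Choosing a Parameter Distance}

The covariance degenerates as modes become pure, so the parameter distance has to depend on the state. We measure a change in the correlation matrix by its effect on the quadratic observables that have variance at most $1$ and a coefficient matrix of operator norm at most $1$. This norm controls the trace distance (Lemma~\ref{lem:distance}). It also controls the error in the variances of those same observables (Lemma~\ref{lem:cov}), with no dependence on a condition number. The second property is what allows iterative refinement.

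\subsection{Spectral Filtering with Noncommuting Statistics}

The quadratic observables have no joint distribution, so we have no data points to discard. We could split them into $2n-1$ commuting groups and treat each group classically, but the errors of the groups would accumulate.

\paragraph{Filtering Before Measuring}
We look for excess variance using the fourth moments of $\rho$, which can be estimated one at a time. A semidefinite program then finds a sum $K$ of squares of quadratic observables whose expectation is too large. From then on, every fresh copy passes through a weak measurement that tends to reject large values of $K$, and we continue with the copies that are accepted.

Successive measurements do not commute, and each of them disturbs the Gaussian part of the state. Lemma~\ref{lem:step} controls this in two ways. First, a step moves a purification of $\rho$ closer to a purification of $\sigma$ whenever it rejects the current state much more often than it would reject $\sigma$. This yields a rough estimate and Theorem~\ref{thm:fidelity}. Second, the total disturbance to $\sigma$ is at most of the order of the square root of its total rejection probability.

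\paragraph{Poisson Tails}
To offset the square root, the refinement steps reject only values of $K$ far out in its tail under $\sigma$. We therefore need tail bounds for a sum of noncommuting squares. We grade the Fock space by particle number and compare $K$ with the Jacobi matrix of the Poisson distribution (Lemma~\ref{lem:tails}). The Poisson tail is the source of the factor $\ell(\eps)$.

\subsection{Paper Organization}

Section~\ref{sec:prelims} collects standard facts. Section~\ref{sec:distance} introduces the parameter distance and Section~\ref{sec:tails} states the tail bounds. Section~\ref{sec:alg} gives the algorithm and proves both theorems, and Section~\ref{sec:final} removes the need to know $\eps$. The appendices contain the optimality argument and two deferred proofs.

\section{Basic Properties of Fermionic Gaussian States}\label{sec:prelims}

\subsection{Notation}

We write $\norm\cdot$, $\norm\cdot_F$ and $\norm\cdot_1$ for the operator, Frobenius and trace norms, and $x_+=\max(x,0)$. For an observable $X$, the notation $\Pr_\sigma[X>t]$ refers to the outcome of measuring $X$ in the state $\sigma$.

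Let $\cA$ be the real vector space of purely imaginary antisymmetric $2n\times2n$ matrices. These matrices are Hermitian. We give $\cA$ the inner product $\ip{A,B}=\frac12\tr(AB)$, and we let $\cC=\{\G\in\cA:\norm\G\le1\}$.

\begin{definition}[Correlation Matrix]
For $A\in\cA$ let $Q_A=\frac12\sum_{a,b}A_{ab}\gamma_a\gamma_b$. The correlation matrix $\G(\rho)\in\cC$ of a state $\rho$ is defined by $\tr(\rho\gamma_a\gamma_b)=(I-\G(\rho))_{ab}$. Equivalently, $\tr(\rho Q_A)=\ip{A,\G(\rho)}$ for all $A\in\cA$.
\end{definition}

We use the following standard facts; see \cite{Bra,BMEL}.

\begin{enumerate}
\item[(G1)] Each $\G\in\cC$ is the correlation matrix of exactly one Gaussian state $\sigma_\G$. Its odd moments vanish. Its even moments obey Wick's theorem: $\tr(\sigma_\G\gamma_{a_1}\cdots\gamma_{a_{2m}})$ is the Pfaffian of the antisymmetric matrix with entries $(I-\G)_{a_ia_j}$ for $i<j$.
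\item[(G2)] A real orthogonal change of the Majorana operators is implemented by a unitary and preserves Gaussianity. Such a change brings any given $A\in\cA$ to the form $\bigoplus_j\alpha_jY$, where $Y=\left(\begin{smallmatrix}0&-i\\i&0\end{smallmatrix}\right)$. Then $Q_A=\sum_j\alpha_jZ_j$ with $Z_j=-i\gamma_{2j-1}\gamma_{2j}$. If $\G=\bigoplus_j\alpha_jY$, then $\sigma_\G=\prod_j(I+\alpha_jZ_j)/2$.
\item[(G3)] If $\sigma$ is Gaussian and $A\in\cA$, then $e^{Q_A}\sigma e^{Q_A}$ is proportional to a Gaussian state.
\end{enumerate}

\subsection{Basic Computations}

\begin{claim}\label{claim:var}
Let $\G\in\cC$ and $S_\pm=\sqrt{I\pm\G}$. The variance of $Q_A$ in $\sigma_\G$ is
\[
V_\G(A):=\tfrac12\norm{S_-AS_+}_F^2=\tfrac12\tr(A^2)-\tfrac12\tr(A\G A\G).
\]
\end{claim}
\begin{proof}
Put $R=I-\G$, so that $R^T=I+\G$. By Wick's theorem and the antisymmetry of $A$, the variance is
\[
\tfrac14\sum_{a,b,c,d}A_{ab}A_{cd}(R_{ad}R_{bc}-R_{ac}R_{bd})=\tfrac12\tr(ARAR^T).
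\]
This equals both stated expressions.
\end{proof}

\subsection{Bures Distance}

The Bures distance is $\DB=(2-2\sqrt F)^{1/2}$. It is a metric, and it satisfies
\begin{equation}\label{eq:bures}
1-F\le\DB^2\le2(1-F),\qquad \DB^2\le2\Dtr.
\end{equation}
By Uhlmann's theorem, $\DB$ is the least Euclidean distance between purifications of the two states \cite{NC}. There is also a projective measurement whose two outcome distributions $p,q$ satisfy $\sum_x(\sqrt{p_x}-\sqrt{q_x})^2=\DB^2$ \cite{FC}.

\begin{claim}\label{claim:mean}
For any states $\omega,\sigma$ and any Hermitian $X$,
\[
|\tr(\omega X)-\tr(\sigma X)|\le\DB(\omega,\sigma)\left(\sqrt{\tr(\omega X^2)}+\sqrt{\tr(\sigma X^2)}\right).
\]
\end{claim}
\begin{proof}
For optimal purifications $\phi,\psi$ the left side is $|\mathrm{Re}\ip{\phi-\psi,X(\phi+\psi)}|$. Now apply Cauchy--Schwarz.
\end{proof}

\section{Correlation Matrix to Trace Distance}\label{sec:distance}

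Our norm depends on a radius $r\ge1$. We will take $r=1$ for trace distance and a large $r$ for fidelity.

\begin{definition}[Admissible Families, Tests and the Local Norm]
Let $\G\in\cC$. A finite family $(A_k)$ in $\cA$ is \emph{$(\G,r)$-admissible} if
\[
\sum_kA_k^2\preceq r^2I\qquad\text{and}\qquad\sum_kV_\G(A_k)\le1.
\]
The associated \emph{$(\G,r)$-test} is the observable $K=\sum_k(Q_{A_k}-\ip{A_k,\G})^2$. A matrix is admissible if it is admissible as a one-element family. For $\Delta\in\cA$ define
\[
\norm\Delta_{\G,r}=\max\{\ip{A,\Delta}:A\text{ is $(\G,r)$-admissible}\},\qquad\norm\Delta_\G=\norm\Delta_{\G,1}.
\]
\end{definition}

This is a norm, and it is nondecreasing in $r$. By (G2) we have $\norm{Q_A-\ip{A,\G}}\le\norm A_1\le\sqrt{2n}\norm A_F$. Hence every $(\G,r)$-test satisfies
\begin{equation}\label{eq:testbound}
0\preceq K\preceq4n^2r^2I,\qquad 0\le\tr(\sigma_\G K)\le1.
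\end{equation}

\subsection{Error in Estimated Variances}

The next lemma plays the role that the covariance perturbation bound plays in \cite{LM}.

\begin{lemma}\label{lem:cov}
Let $\G,\G'\in\cC$ and $\delta=\norm{\G'-\G}_{\G,r}$. For every $(\G,r)$-admissible family $(A_k)$ with test $K$,
\begin{align}
\Big|\sum_kV_{\G'}(A_k)-\sum_kV_\G(A_k)\Big|&\le4r\delta+2r^2\delta^2,\label{eq:cov1}\\
|\tr(\sigma_{\G'}K)-\tr(\sigma_\G K)|&\le4r\delta+3r^2\delta^2.\label{eq:cov2}
\end{align}
In particular, $\tr(\sigma_{\G'}K)\le(1+2r\delta)^2$.
\end{lemma}
\begin{proof}
Let $\Delta=\G'-\G$ and $B=\sum_kA_k\G A_k$. The matrix $B$ is Hermitian and purely imaginary, so $B\in\cA$. By Claim~\ref{claim:var},
\begin{equation}\label{eq:expand}
\sum_kV_{\G'}(A_k)-\sum_kV_\G(A_k)=-2\ip{B,\Delta}-\tfrac12\sum_k\tr(A_k\Delta A_k\Delta).
\end{equation}

For the linear term we show that $B/(2r)$ is itself admissible. Since $-I\preceq\G\preceq I$, we have $\norm B\le r^2$. Since $2\G=S_+^2-S_-^2$,
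\[
2S_-BS_+=\sum_k(S_-A_kS_+)(S_+A_kS_+)-\sum_k(S_-A_kS_-)(S_-A_kS_+).
\]
View each sum as a block row times a block column. The factor with blocks $S_-A_kS_+$ has Frobenius norm $(2\sum_kV_\G(A_k))^{1/2}\le\sqrt2$. The other factor has operator norm at most $2r$, because $\norm{S_\pm}^2\le2$ and $\sum_kA_k^2\preceq r^2I$. Thus $\norm{S_-BS_+}_F\le2\sqrt2\,r$, which says that $V_\G(B)\le4r^2$. It follows that $|\ip{B,\Delta}|\le2r\delta$.

For the quadratic term we may assume $\Delta\neq0$. Since $V_\G(A)\le\norm A_F^2$ for all $A$, the matrix $\Delta/\norm\Delta_F$ is admissible, and so $\norm\Delta_F\le2\delta$. Therefore
\[
\tfrac12\sum_k|\tr(A_k\Delta A_k\Delta)|\le\tfrac12\sum_k\norm{A_k\Delta}_F^2\le\tfrac12r^2\norm\Delta_F^2\le2r^2\delta^2.
\]
Substituting both bounds into \eqref{eq:expand} proves \eqref{eq:cov1}.

Finally, $\tr(\sigma_{\G'}K)=\sum_kV_{\G'}(A_k)+\sum_k\ip{A_k,\Delta}^2$. For every real unit vector $u$, the matrix $\sum_ku_kA_k$ is admissible by Cauchy--Schwarz. Hence $\sum_k\ip{A_k,\Delta}^2\le\delta^2$, which gives \eqref{eq:cov2}.
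\end{proof}

\begin{corollary}\label{cor:norms}
If $\norm{\G'-\G}_{\G,r}\le1/(8r)$, then $\frac12\norm\cdot_{\G,r}\le\norm\cdot_{\G',r}\le2\norm\cdot_{\G,r}$.
\end{corollary}
\begin{proof}
The right side of \eqref{eq:cov1} is at most $3/4$. So if $A$ is $(\G,r)$-admissible, then $A/2$ is $(\G',r)$-admissible. Conversely, let $A$ be $(\G',r)$-admissible and put $s^2=V_\G(A)$. If $s>1$, then \eqref{eq:cov1} applied to $A/s$ gives $1\le s^{-2}+3/4$, so $s\le2$. In either case $A/2$ is $(\G,r)$-admissible.
\end{proof}

\subsection{Distance Bounds}

To compare two Gaussian states we differentiate along the segment between their correlation matrices. This method, and the first inequality below, come from \cite{BMEL}. The second inequality is of Cram\'er--Rao type.

\begin{claim}\label{claim:grad}
Let $X$ be Hermitian, and let $G\in\cA$ be the gradient of the polynomial $\G\mapsto\tr(\sigma_\G X)$ at a point $\G\in\cC$. Then $\norm G\le\norm X$ and $V_\G(G)\le\tr(\sigma_\G X^2)$.
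\end{claim}
\begin{proof}
By (G2) we may assume that $G=\bigoplus_jg_jY$ with $|g_1|=\norm G$. Let $\gamma_S$ be the product of the $\gamma_a$ with $a\in S$, in increasing order. By (G1),
\[
\sigma_\G=2^{-n}\sum_{|S|\text{ even}}\operatorname{Pf}(-\G_{S,S})\,\gamma_S^\dagger.
\]
In the direction $Y\oplus0$, the derivative of the Pfaffian is $i\operatorname{Pf}(-\G_{S',S'})$ if $S=\{1,2\}\sqcup S'$, and zero otherwise. So the derivative of $\sigma_\G$ is $\sigma_{\G^0}Z_1$, where $\G^0\in\cC$ is $\G$ with its first two rows and columns set to zero. Hence $|g_1|=|\tr(\sigma_{\G^0}Z_1X)|\le\norm X$.

For the second inequality, consider the states proportional to $e^{sQ_G/2}\sigma_\G e^{sQ_G/2}$. By (G3) they equal $\sigma_{\G_s}$ for a smooth curve with $\G_0=\G$. For every Hermitian $X'$,
\[
\frac{d}{ds}\tr(\sigma_{\G_s}X')\Big|_{s=0}=\mathrm{Re}\,\tr\big(\sigma_\G X'(Q_G-\ip{G,\G})\big).
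\]
The left side equals $\ip{G,\dot\G_0}$ both for $X'=Q_G$ and for $X'=X$. The right side equals $V_\G(G)$ in the first case and is at most $(\tr(\sigma_\G X^2)V_\G(G))^{1/2}$ in the second. The inequality follows.
\end{proof}

\begin{lemma}\label{lem:distance}
Let $\G,\G'\in\cC$.
\begin{enumerate}
\item[(a)] If $\norm{\G'-\G}_\G\le1/8$, then $\Dtr(\sigma_\G,\sigma_{\G'})\le\norm{\G'-\G}_\G$.
\item[(b)] If $\norm{\G'-\G}_{\G,r}\le1/(8r)$, then $\DB(\sigma_\G,\sigma_{\G'})\le1/r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Delta=\G'-\G$, and for $t\in[0,1]$ let $\G_t=\G+t\Delta$ and $\sigma_t=\sigma_{\G_t}$. Take $r=1$ in part (a). In both parts, Corollary~\ref{cor:norms} gives $\norm\Delta_{\G_t,r}\le2\norm\Delta_{\G,r}$.

(a) If $\norm X\le1$, then the gradient at $\G_t$ is $(\G_t,1)$-admissible by Claim~\ref{claim:grad}. So $|\frac d{dt}\tr(\sigma_tX)|\le2\norm\Delta_\G$. Integrate over $t$ and maximize over $X$.

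(b) Let $(\Pi_x)$ be a projective measurement attaining the Bures distance, with outcome distributions $p$ under $\sigma_0$ and $q$ under $\sigma_1$. Omitting outcomes with $p_x=q_x=0$, put
\[
X=\sum_x\frac{q_x-p_x}{q_x+p_x}\Pi_x,\qquad\chi=\sum_x\frac{(q_x-p_x)^2}{q_x+p_x}\ge\DB(\sigma_0,\sigma_1)^2.
\]
Then $\norm X\le1$, $\tr(\sigma_1X)-\tr(\sigma_0X)=\chi$ and $\tr(\sigma_0X^2)\le\chi$. Let $w(t)=(\tr(\sigma_tX^2)+r^{-2})^{1/2}$. By Claim~\ref{claim:grad} and $X^4\preceq X^2$, the gradients for $X$ and for $X^2$ are both $(\G_t,r)$-admissible after division by $w(t)$. Hence
\[
\Big|\frac d{dt}\tr(\sigma_tX)\Big|\le\frac{w(t)}{4r},\qquad\Big|\frac d{dt}\tr(\sigma_tX^2)\Big|\le\frac{w(t)}{4r}.
\]
The second bound gives $|w'|\le1/(8r)$, so $w(t)\le\sqrt\chi+9/(8r)$. Integrating the first bound now shows that $y=r\sqrt\chi$ satisfies $4y^2\le y+9/8$. Thus $y\le1$.
\end{proof}

\section{Tail Bounds on Quadratic Observables}\label{sec:tails}

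The refinement steps need a test to be almost never large in the true Gaussian state. Its summands need not commute, but its moments are still dominated by Poisson moments.

\begin{lemma}\label{lem:tails}
Let $\sigma$ be Gaussian and let $K=\sum_k(Q_{A_k}-c_k)^2$, where $A_k\in\cA$ and $c_k\in\mathbb R$. Suppose that $\sum_kA_k^2\preceq I$ and $\tr(\sigma K)\le1$. If $\xi$ is a Poisson variable with mean $1$, then
\[
\tr(\sigma K^p)\le\E\,(4\xi)^{2p}\qquad\text{for all integers }p\ge0.
\]
\end{lemma}

The proof is in Appendix~\ref{app:tails}. We use the lemma in the following form.

\begin{corollary}\label{cor:tails}
Let $\eps\le1/250$, and let $L=8t$, where $t\ge3$ is the least integer with $(e/t)^t\le\eps^8$. Then $24\le L\le O(\ell(\eps))$. If $K$ is a test of radius $1$ and $\sigma$ is a Gaussian state with $\tr(\sigma K)\le4$, then
\[
\Pr_\sigma[K>L^2]\le\eps,\qquad\tr\big(\sigma(K-L^2)_+\big)\le\eps^3.
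\]
\end{corollary}
\begin{proof}
The bounds on $L$ follow from its definition. Apply Lemma~\ref{lem:tails} to $K/4$ and sum the power series. For $s\ge0$ this gives
\[
\tr\big(\sigma\cosh(s\sqrt K/8)\big)\le\E\cosh(s\xi)\le\exp(e^s-1).
\]
Markov's inequality with $s=\log t$ yields $\Pr_\sigma[K>L^2]\le(2/e)(e/t)^t\le\eps^8$. The lemma also gives $\tr(\sigma K^2)\le8^4\,\E\xi^4=15\cdot8^4\le250^2$. By Cauchy--Schwarz, $\tr(\sigma(K-L^2)_+)\le250\eps^4\le\eps^3$.
\end{proof}

\section{Learning Algorithm}\label{sec:alg}

\subsection{Basic Reductions}

Write $\sigma=\sigma_{\G^*}$ for the Gaussian state close to $\rho$. We may assume that $\eps$ is below a small universal constant $\eps_0$, since otherwise both theorems hold trivially. We take $L$ from Corollary~\ref{cor:tails}.

\begin{definition}[Filter]
A \emph{filter} of radius $r$ and length $m$ is an operator $M=(I-E_m)\cdots(I-E_1)$ with $E_j=(K_j-\theta)_+/(8n^2r^2)$, where each $K_j$ is a test of radius $r$ and $\theta\ge0$. Its \emph{acceptance probability} is $\tr(M\rho M^\dagger)$, and the \emph{filtered state} is $\omega=M\rho M^\dagger/\tr(M\rho M^\dagger)$. The \emph{excess} of a $(\hG,r)$-test $K$ is $\tr(\omega K)-\tr(\sigma_{\hG}K)$.
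\end{definition}

By \eqref{eq:testbound} we have $0\preceq E_j\preceq I/2$, so $M$ is a contraction. The algorithm stores a classical description of $M$ and accesses $\rho$ only through two subroutines.

\begin{lemma}\label{lem:implement}
Let $M$ be a filter of radius $r$ and length $m$ with acceptance probability at least $1/2$. Each of the following tasks can be performed with probability $1-\beta$ in time $\poly(n,r,m,1/\zeta,\log(1/\beta))$, acting on one copy of $\rho$ at a time.
\begin{itemize}
\item $\textsc{Mean}(M,r,\zeta)$: return $\tG\in\cC$ with $\norm{\tG-\G(\omega)}_{\G,r}\le\zeta$ for all $\G\in\cC$.
\item $\textsc{FindTest}(M,\hG,r,\zeta)$: return a number $\lambda\ge0$ that bounds the excess of every $(\hG,r)$-test from above, together with one such test $K$ whose excess is at least $\lambda-\zeta$.
\end{itemize}
\end{lemma}

The proof uses phase estimation and semidefinite programming, and is in Appendix~\ref{app:implement}. We make $O(n^2\log(1/\eps))$ calls in total, each on fresh copies. By a union bound, we may assume from now on that all of them succeed.

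\subsection{Algorithm Description}

As in \cite{LM}, we compute a rough estimate and then refine it repeatedly. Each refinement starts again from the unfiltered state.

\paragraph{\textsc{Full Algorithm}$(\eps)$}
\begin{enumerate}
\item Set $\hG\leftarrow\textsc{Rough Estimate}(\sqrt{2\eps})$ and $\delta\leftarrow1/16$.
\item Repeat $\lceil\log_2(1/\eps)\rceil$ times: set $\hG\leftarrow\textsc{Refine}(\hG,\delta,\eps)$ and then $\delta\leftarrow\delta/2+40\eps L$.
\item Output $\hG$.
\end{enumerate}

\paragraph{\textsc{Rough Estimate}$(h)$}
\begin{enumerate}
\item Set $r=1/(320h)$ and $M\leftarrow I$.
\item Set $\hG\leftarrow\textsc{Mean}(M,r,h)$ and $(K,\lambda)\leftarrow\textsc{FindTest}(M,\hG,r,h)$.
\item If $\lambda\le15$, output $\hG$.
\item Otherwise let $E=K/(8n^2r^2)$, set $M\leftarrow(I-E)M$ and return to step 2.
\end{enumerate}

\paragraph{\textsc{Refine}$(\hG,\delta,\eps)$}
\begin{enumerate}
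\item Set $M\leftarrow I$.
\item Set $(K,\lambda)\leftarrow\textsc{FindTest}(M,\hG,1,\eps)$.
\item If $\lambda\le5\delta+5\eps L^2$, output $\tG=\textsc{Mean}(M,1,\eps)$.
\item Otherwise let $E=(K-L^2)_+/(8n^2)$, set $M\leftarrow(I-E)M$ and return to step 2.
\end{enumerate}

The analysis rests on one lemma for each procedure.

\begin{lemma}\label{lem:rough}
If $\DB(\rho,\sigma)\le h\le1/320$, then \textsc{Rough Estimate} stops after at most $n^2$ updates of $M$. Its output satisfies
\[
\norm{\G^*-\hG}_{\hG,r}\le40h=\frac1{8r}.
\]
\end{lemma}

\begin{lemma}\label{lem:refine}
Suppose that $\Dtr(\rho,\sigma)\le\eps$ and that $\hG\in\cC$ satisfies $\norm{\G^*-\hG}_{\hG}\le\delta\le1/16$. Then \textsc{Refine} stops after at most $40n^2$ updates of $M$. Its output satisfies
\[
\norm{\G^*-\tG}_{\tG}\le16\sqrt{\eps\delta}+32\eps L\le\delta/2+40\eps L.
\]
\end{lemma}

\subsection{Filtering Preliminaries}

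Classically, one tracks the numbers of good and bad points that have been removed. The following inequality replaces that count.

\begin{lemma}\label{lem:step}
For any vectors $\phi,\psi$ and any operator $0\preceq E\preceq I/2$,
\begin{equation}\label{eq:step}
\norm{(I-E)\phi-\psi}^2\le\norm{\phi-\psi}^2+\ip{\psi,E\psi}-\tfrac12\ip{\phi,E\phi}.
\end{equation}
Consequently, every filter $M=(I-E_m)\cdots(I-E_1)$ satisfies
\begin{equation}\label{eq:union}
\norm{M\sigma M^\dagger-\sigma}_1\le2\Big(\sum_j\tr(\sigma E_j)\Big)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
The left side of \eqref{eq:step} equals
\[
\norm{\phi-\psi}^2-2\ip{\phi,E\phi}+2\,\mathrm{Re}\ip{\psi,E\phi}+\ip{\phi,E^2\phi}.
\]
Now use $2\,\mathrm{Re}\ip{\psi,E\phi}\le\ip{\psi,E\psi}+\ip{\phi,E\phi}$ and $E^2\preceq E/2$. For \eqref{eq:union}, let $\psi$ purify $\sigma$ and apply \eqref{eq:step} repeatedly, starting from $\phi=\psi$. This gives $\norm{M\psi-\psi}^2\le\sum_j\tr(\sigma E_j)$. Since $M$ is a contraction, $\norm{M\sigma M^\dagger-\sigma}_1\le2\norm{M\psi-\psi}$.
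\end{proof}

\subsection{Analysis of Rough Estimate}

\begin{proof}[Proof of Lemma~\ref{lem:rough}]
Fix purifications $\phi$ of $\rho$ and $\psi$ of $\sigma$ with $\norm{\phi-\psi}\le h$. We show that every update decreases $\norm{M\phi-\psi}^2$. Assume inductively that $\norm{M\phi-\psi}\le h$. Then the acceptance probability is at least $(1-h)^2\ge1/2$, and normalizing $M\phi$ shows that $\DB(\omega,\sigma)\le2h$.

Let $\delta=\norm{\G^*-\hG}_{\hG,r}$ for the current estimate $\hG$. Choose an admissible $A$ attaining this norm, and put $X=Q_A-\ip{A,\hG}$. Then $\tr(\sigma X)=\delta$, and the guarantee of \textsc{Mean} gives $|\tr(\omega X)|\le h$. Since $X^2$ is a test, we have $\tr(\omega X^2)\le\lambda+1$. Lemma~\ref{lem:cov} gives $\tr(\sigma X^2)\le(1+2r\delta)^2$. By Claim~\ref{claim:mean},
\[
\delta\le h+2h\big(\sqrt{\lambda+1}+1+2r\delta\big).
\]
As $4hr\le1/2$, this rearranges to
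\begin{equation}\label{eq:rough}
\delta\le10h\sqrt{\lambda+1}.
\end{equation}
If the procedure stops, then $\lambda\le15$ and so $\delta\le40h$, as claimed.

Suppose instead that $\lambda>15$. Then $1\le\sqrt{\lambda+1}/4$, and \eqref{eq:rough} gives $2r\delta\le\sqrt{\lambda+1}/16$. By Lemma~\ref{lem:cov},
\[
\tr(\sigma K)\le(1+2r\delta)^2\le\frac{25}{256}(\lambda+1)\le\frac\lambda8.
\]
On the other hand,
\[
\ip{M\phi,KM\phi}\ge(1-h)^2\tr(\omega K)\ge(1-h)^2(\lambda-h)\ge\frac{3\lambda}4.
\]
By \eqref{eq:step}, the update decreases $\norm{M\phi-\psi}^2$ by at least $(\lambda/4)/(8n^2r^2)\ge h^2/n^2$. This preserves the induction hypothesis, and it can happen at most $n^2$ times.
\end{proof}

\subsection{Analysis of Iterative Refinement Steps}

Assume the hypotheses of Lemma~\ref{lem:refine}. By Lemma~\ref{lem:cov}, every $(\hG,1)$-test $K$ satisfies
\begin{equation}\label{eq:known}
|\tr(\sigma K)-\tr(\sigma_{\hG}K)|\le5\delta.
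\end{equation}
In particular $\tr(\sigma K)\le4$, so Corollary~\ref{cor:tails} applies to all of these tests. We first show that the filtered state stays close to $\sigma$ in trace distance.

\begin{claim}\label{claim:invariant}
Throughout \textsc{Refine}, the acceptance probability is at least $1-4\eps$ and $\Dtr(\omega,\sigma)\le4\eps$. There are at most $40n^2$ updates.
\end{claim}
\begin{proof}
Let $M_j$, $\omega_j$ and $p_j$ be the filter, the filtered state and the acceptance probability after $j$ updates. Let $b_j=\tr(\omega_{j-1}E_j)\le1/2$. We prove by induction on $m$ that
\[
p_m\ge1-4\eps,\qquad\Dtr(\omega_m,\sigma)\le4\eps,\qquad\sum_{j\le m}b_j\le5\eps.
\]
These hold for $m=0$. Assume that they hold for all indices below $m$, and let $K$ be the test used in some update $j\le m$. The observable $\min(K,L^2)$ lies between $0$ and $L^2I$, so
\[
\tr(\omega_{j-1}\min(K,L^2))\le\tr(\sigma\min(K,L^2))+4\eps L^2\le\tr(\sigma K)+4\eps L^2.
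\]
The excess of $K$ is at least $5\delta+5\eps L^2-\eps$. Together with \eqref{eq:known}, this gives
\[
\tr\big(\omega_{j-1}(K-L^2)_+\big)\ge\tr(\omega_{j-1}K)-\tr(\sigma K)-4\eps L^2\ge\eps L^2-\eps\ge\eps.
\]
Comparing with Corollary~\ref{cor:tails}, we obtain
\begin{equation}\label{eq:ratio}
b_j\ge\frac{\eps}{8n^2},\qquad\tr(\sigma E_j)\le\frac{\eps^3}{8n^2}\le\eps^2b_j.
\end{equation}

We have $\sum_{j\le m}b_j\le5\eps+1/2\le1$, so \eqref{eq:union} gives $\norm{M_m\sigma M_m^\dagger-\sigma}_1\le2\eps$. Since $M_m$ is a contraction and $\norm{\rho-\sigma}_1\le2\eps$, it follows that
\[
\norm{M_m\rho M_m^\dagger-\sigma}_1\le4\eps.
\]
Taking traces shows that $p_m\ge1-4\eps$. Normalization moves $M_m\rho M_m^\dagger$ by $1-p_m$ in trace norm, so $\Dtr(\omega_m,\sigma)\le4\eps$. Finally,
\[
p_j=p_{j-1}\tr\big(\omega_{j-1}(I-E_j)^2\big)\le p_{j-1}(1-b_j),
\]
and therefore $\sum_{j\le m}b_j\le-\log(1-4\eps)\le5\eps$. This completes the induction. The bound on the number of updates follows from \eqref{eq:ratio}.
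\end{proof}

When the procedure stops, we can examine one observable at a time. What remains is the usual one-dimensional argument from robust statistics.

\begin{proof}[Proof of Lemma~\ref{lem:refine}]
Let $\omega$ be the final filtered state. Fix a $(\hG,1)$-admissible $A$ and put $X=Q_A-\ip{A,\hG}$. By the stopping rule and \eqref{eq:known},
\[
\tr(\omega X^2)\le\tr(\sigma X^2)+10\delta+5\eps L^2.
\]
By Claim~\ref{claim:invariant} and Corollary~\ref{cor:tails},
\[
\tr(\omega\min(X^2,L^2))\ge\tr(\sigma X^2)-\eps^3-4\eps L^2,\qquad\Pr_\omega[|X|>L]\le5\eps.
\]
Subtracting gives $\tr(\omega(X^2-L^2)_+)\le10(\delta+\eps L^2)$. Since $(|x|-L)_+^2\le(x^2-L^2)_+$, Cauchy--Schwarz yields
\[
\tr\big(\omega(|X|-L)_+\big)\le\sqrt{50\eps(\delta+\eps L^2)},\qquad\tr\big(\sigma(|X|-L)_+\big)\le\eps^2.
\]
If we clip $X$ to the interval $[-L,L]$, its expectations in $\omega$ and $\sigma$ differ by at most $8\eps L$. Hence
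\[
|\ip{A,\G(\omega)-\G^*}|=|\tr(\omega X)-\tr(\sigma X)|\le8\eps L+\sqrt{50\eps(\delta+\eps L^2)}+\eps^2.
\]
Maximize over $A$ and add the error $\eps$ of \textsc{Mean}. Using $L\ge24$, we get
\[
\norm{\tG-\G^*}_{\hG}\le8\sqrt{\eps\delta}+16\eps L.
\]
Because $\delta\le1/16$ and $\eps\le\eps_0$, this implies $\norm{\tG-\hG}_{\hG}\le1/8$. Corollary~\ref{cor:norms} then lets us pass to the norm at $\tG$ at the cost of a factor $2$. The last inequality of the lemma follows from $16\sqrt{\eps\delta}\le\delta/2+128\eps$.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:bures} we have $\DB(\rho,\sigma)\le\sqrt{2\eps}$. The local norm is nondecreasing in $r$, so Lemma~\ref{lem:rough} shows that the first estimate satisfies $\norm{\G^*-\hG}_{\hG}\le40\sqrt{2\eps}\le1/16$. By Lemma~\ref{lem:refine}, the inequalities $\norm{\G^*-\hG}_{\hG}\le\delta\le1/16$ then hold after every round. After $j$ rounds we have $\delta\le2^{-j}+80\eps L$, so at the end
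\begin{equation}\label{eq:final}
\norm{\G^*-\hG}_{\hG}\le81\eps L.
\end{equation}
Lemma~\ref{lem:distance}(a) gives $\Dtr(\rho,\sigma_{\hG})\le\eps+81\eps L=O(\eps\,\ell(\eps))$. There are $O(n^2\log(1/\eps))$ subroutine calls, each on a filter of length $O(n^2)$, so Lemma~\ref{lem:implement} gives the resource bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fidelity}]
Again $\DB(\rho,\sigma)\le h:=\sqrt{2\eps}$ by \eqref{eq:bures}. Run only \textsc{Rough Estimate}$(h)$ and let $\hs=\sigma_{\hG}$. Lemma~\ref{lem:rough} and Lemma~\ref{lem:distance}(b) give $\DB(\hs,\sigma)\le320h$. Therefore $1-F(\rho,\hs)\le(321h)^2=O(\eps)$.

Now let $\sigma$ be pure. Rounding each $\alpha_j$ in the normal form of $\hG$ to the nearer of $\pm1$ produces a pure Gaussian state $\hs'$ that projects onto a top eigenvector of $\hs$. Then $F(\hs,\hs')=\norm{\hs}\ge F(\hs,\sigma)$. Hence $\DB(\rho,\hs')\le641h$, and we output $\hs'$.
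\end{proof}

\section{Final Steps}\label{sec:final}

The distance from a mixed state to the Gaussian class cannot be estimated with polynomially many copies \cite{BMEL}. We can still adapt to it by comparing the outputs of several runs, as in Lepski's method. Let $\opt_{\mathrm{tr}}$ and $\opt_F$ be the least trace distance and the least infidelity between $\rho$ and a Gaussian state.

\begin{corollary}
Given only a parameter $\eta>0$, one can achieve the error bound of Theorem~\ref{thm:main} with $\eps=\max(\opt_{\mathrm{tr}},\eta)$, or that of Theorem~\ref{thm:fidelity} with $\eps=\max(\opt_F,\eta)$, whenever this $\eps$ is below $0.01$. The time and the number of copies are $\poly(n/\eta)$.
\end{corollary}
\begin{proof}
Let $\sigma_{\G^*}$ be an optimal Gaussian state. Run the relevant algorithm with $\eps_j=2^{-j}\eps_0$ for $j=0,1,\dots$ until $\eps_j\le\eta$. Abort any run that exceeds the resource bounds proved above, and let it return $0$. Call run $j$ \emph{valid} if $\eps_j$ is at least the optimum. If no run is valid, there is nothing to prove.

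By \eqref{eq:final} or Lemma~\ref{lem:rough}, a valid run returns $\hG_j$ with $\norm{\G^*-\hG_j}_{\hG_j,r_j}\le\delta_j$. For trace distance, $r_j=1$ and $\delta_j=C\eps_j\ell(\eps_j)$ for a universal constant $C$. For fidelity, $r_j=1/(320\sqrt{2\eps_j})$ and $\delta_j=1/(8r_j)$. If $i\le j$ are both valid, then two applications of Corollary~\ref{cor:norms} give
\[
\norm{\hG_j-\hG_i}_{\hG_i,r_i}\le\delta_i+2\norm{\hG_j-\G^*}_{\G^*,r_j}\le\delta_i+4\delta_j\le5\delta_i.
\]
For all pairs $i\le j$, compute the left side to accuracy $\delta_i/2$ by convex programming. Output $\hG_j$ for the largest $j$ whose computed value is at most $5.5\delta_i$ for every $i\le j$.

If $i$ is the last valid run, then $j\ge i$ and $\norm{\hG_j-\hG_i}_{\hG_i,r_i}\le6\delta_i$. Apply Lemma~\ref{lem:distance}(a), or part (b) with radius $r_i/6$; both apply when $\eps_0$ is small. The output is within trace distance $6\delta_i$, or Bures distance $6/r_i$, of $\sigma_{\hG_i}$. Since $\eps_i\le2\eps$, the triangle inequality finishes the proof.
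\end{proof}

\appendix

\section{Further Discussion of Results}\label{app:opt}

We explain why the error in Theorem~\ref{thm:main} is optimal. A statistical query of tolerance $\tau$ to a distribution returns the expectation of a chosen $[-1,1]$-valued function to within $\tau$. A quantum statistical query to $\rho$ returns $\tr(\rho X)$ to within $\tau$, for a chosen observable with $\norm X\le1$. Computation between queries is not restricted.

\begin{theorem}[\cite{ADKL}]\label{thm:sq}
Consider a statistical query algorithm that is given $\eps$ and access to a distribution on $\{0,1\}^n$ within total variation distance $\eps$ of a product distribution. If it learns that product distribution to error $o(\eps\,\ell(\eps))$, then it makes $n^{\omega(1)}$ queries or a query of tolerance $n^{-\omega(1)}$.
\end{theorem}

\begin{corollary}
The same lower bound holds for quantum statistical query algorithms that achieve error $o(\eps\,\ell(\eps))$ in the setting of Theorem~\ref{thm:main}.
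\end{corollary}
\begin{proof}
As in \cite{ADKL}, regard a distribution as a diagonal state. Product distributions become Gaussian states by (G2). A quantum query to a diagonal state is the classical query given by the diagonal of the observable. From the output $\hs$, select the product distribution closest to the diagonal of $\hs$. This takes no queries and at most doubles the distance to the unknown product distribution. Now apply Theorem~\ref{thm:sq}.
\end{proof}

Appendix~\ref{app:implement} shows that our algorithm makes $\poly(n/\eps)$ quantum statistical queries of tolerance $1/\poly(n/\eps)$. The same reduction therefore turns it into a statistical query algorithm for product distributions with error $O(\eps\,\ell(\eps))$. So Theorem~\ref{thm:sq} is tight.

\section{Omitted Proofs from Section~\ref{sec:tails}}\label{app:tails}

\begin{proof}[Proof of Lemma~\ref{lem:tails}]
\emph{Reduction to the vacuum.} Let $\sigma=\sigma_\G$. The matrix
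\[
\begin{pmatrix}\G&i\sqrt{I-\G^2}\\-i\sqrt{I-\G^2}&-\G\end{pmatrix}
\]
is Hermitian and purely imaginary, and it squares to $I$. So it is the correlation matrix of a pure Gaussian state on twice as many modes. By (G1), this state agrees with $\sigma$ on polynomials in the original Majorana operators. After padding the $A_k$ with zeros, we may therefore assume that $\sigma$ is pure. By (G2) we may further assume that it is the vacuum $\Omega$ of the annihilation operators $a_j=(\gamma_{2j-1}+i\gamma_{2j})/2$.

We can write $\gamma=\sqrt2(Wa+\overline Wa^\dagger)$, where $W$ is the isometry with columns $(e_{2j-1}-ie_{2j})/\sqrt2$. Substituting and normal ordering gives
\[
X_k:=Q_{A_k}-c_k=s_kI+D_k+P_k+P_k^\dagger,
\]
where $s_k$ is real and
\[
D_k=\sum_{i,j}(H_k)_{ij}a_i^\dagger a_j,\qquad H_k=2W^\dagger A_kW,\qquad P_k=\tfrac12\sum_{i,j}(g_k)_{ij}a_i^\dagger a_j^\dagger
\]
for some antisymmetric matrices $g_k$. The two hypotheses of the lemma imply
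\begin{equation}\label{eq:hyp}
\sum_kH_k^2\preceq4W^\dagger\Big(\sum_kA_k^2\Big)W\preceq4I,\qquad\sum_k\big(s_k^2+\norm{P_k\Omega}^2\big)=\tr(\sigma K)\le1.
\end{equation}

\emph{Bounds at fixed particle number.} Let $\phi$ be a unit vector with exactly $N$ particles, viewed as an antisymmetric $N$-tensor. On such vectors $D_k$ acts as a sum of $N$ copies of $H_k$, one on each tensor factor. By the triangle inequality and \eqref{eq:hyp},
\[
\Big(\sum_k\norm{D_k\phi}^2\Big)^{1/2}\le2N.
\]
Next we use a bound on pair operators that goes back to Yang \cite{Yang}. The anticommutation relations imply that $\sum_ju_ja_j$ has operator norm $\norm u_2$. Also $\sum_i\norm{a_i\phi}^2=N$ and $\norm{P_k\Omega}^2=\frac12\norm{g_k}_F^2$. Thus
\[
\norm{P_k^\dagger\phi}\le\tfrac12\sum_i\norm{(g_k)_{i,\cdot}}_2\,\norm{a_i\phi}\le\tfrac12\norm{g_k}_F\sqrt N=\norm{P_k\Omega}\sqrt{N/2}.
\]
Applying this bound on the space with $N+2$ particles and taking adjoints gives $\norm{P_k\phi}\le\norm{P_k\Omega}\sqrt{N/2+1}$.

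\emph{Comparison with a Jacobi matrix.} Let $\mathbf X$ be the column operator $\phi\mapsto(X_k\phi)_k$, so that $K=\mathbf X^\dagger\mathbf X$. Let $\Pi_j$ project onto the vectors with $2j$ particles, acting componentwise on the target space of $\mathbf X$. The bounds above and \eqref{eq:hyp} give
\[
\norm{\Pi_j\mathbf X\Pi_j}\le1+4j,\qquad\norm{\Pi_{j+1}\mathbf X\Pi_j}\le\sqrt{j+1},\qquad\norm{\Pi_j\mathbf X\Pi_{j+1}}\le\sqrt{j+1},
\]
and all other blocks vanish. Hence $\norm{\Pi_{j'}\mathbf X\Pi_j}\le4J_{j'j}$, where $J$ is the symmetric tridiagonal matrix indexed by $j\ge0$ with
\[
J_{jj}=j+1,\qquad J_{j,j+1}=\sqrt{j+1}.
\]
The same bounds hold for $\mathbf X^\dagger$. Both operators preserve the parity of the particle number, so we may insert $\sum_j\Pi_j$ between consecutive factors to obtain
\[
\ip{\Omega,(\mathbf X^\dagger\mathbf X)^p\Omega}\le4^{2p}(J^{2p})_{00}.
\]
The orthonormal polynomials of the Poisson distribution with mean $1$ are the Charlier polynomials. They satisfy $q_0=1$ and
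\[
xq_j(x)=\sqrt{j+1}\,q_{j+1}(x)+(j+1)q_j(x)+\sqrt j\,q_{j-1}(x).
\]
So $J$ represents multiplication by $x$ in this basis, and $(J^{2p})_{00}=\E\,\xi^{2p}$.
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:alg}}\label{app:implement}

\begin{proof}[Proof of Lemma~\ref{lem:implement}]
\emph{Applying the filter.} Let $K$ be one of the tests in $M$, and put $K'=K/(8n^2r^2)$. This operator has degree at most four in the Majorana operators and has spectrum in $[0,1/2]$. It is therefore a known combination of $O(n^4)$ Pauli strings with bounded coefficients, and $e^{iK't}$ can be simulated by product formulas \cite{NC}. The corresponding factor of $M$ is $f(K')$ for an explicit $1$-Lipschitz function $f$ with values in $[0,1]$.

Run phase estimation for $e^{iK'}$ coherently. Controlled on the estimate $y$, rotate an ancilla qubit so that its amplitude on $|0\rangle$ is $f(y)$. Then undo the phase estimation, and accept if all ancillas are zero. On an eigenvector of $K'$ with eigenvalue $x$, the accepting branch acts as multiplication by $\E f(y)$, and $|\E f(y)-f(x)|\le\E|y-x|$. Hence $\poly(n,m,1/\kappa)$ gates implement this factor to operator norm error $\kappa/m$. Composing the $m$ factors, with fresh ancillas for each, implements $M$ to error $\kappa$.

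\emph{Estimating moments.} Apply this circuit to a copy of $\rho$. If it accepts, measure a Pauli string $P$ and record the outcome; otherwise record $0$. The recorded value has mean within $2\kappa$ of $\tr(\rho M^\dagger PM)$. We do this for the $O(n^4)$ strings of Majorana degree $0$, $2$ or $4$. The acceptance probability is at least $1/2$, so by Hoeffding's inequality we can estimate all of these moments of $\omega$ to accuracy $O(\kappa)$ with $\poly(n,1/\kappa,\log(1/\beta))$ copies. This is our only access to $\rho$. Each estimate is a quantum statistical query, since $\norm{M^\dagger PM}\le1$. We take $\kappa=\zeta/\poly(n,r)$ sufficiently small.

\emph{The subroutine} \textsc{Mean}. Form the estimated correlation matrix and scale it by $1-O(n\kappa)$ so that it lies in $\cC$. The guarantee follows from $\norm\Delta_{\G,r}\le\frac r2\norm\Delta_1$, which holds for all $\G\in\cC$.

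\emph{The subroutine} \textsc{FindTest}. Fix an orthonormal basis $(B_u)$ of $\cA$, and let $R_u=Q_{B_u}-\ip{B_u,\hG}$. If $x_k$ is the coordinate vector of $A_k$, then $U=\sum_kx_kx_k^T$ ranges over all real positive semidefinite matrices as the family varies. The test of the family is $K=\sum_{u,v}U_{uv}R_uR_v$, and the family is admissible exactly when
\[
\sum_{u,v}U_{uv}B_uB_v\preceq r^2I\qquad\text{and}\qquad\sum_{u,v}U_{uv}\tr(\sigma_{\hG}R_uR_v)\le1.
\]
These constraints do not depend on $\rho$, and Claim~\ref{claim:var} makes them explicit. They imply $\tr U\le nr^2$. The feasible region also contains a ball of radius $1/\poly(n)$ about a small multiple of the identity.

The excess is linear in $U$, with coefficients determined by the moments of $\omega$ of degree at most four. For small enough $\kappa$, the estimated excess is within $\zeta/4$ of the true excess on the whole feasible region. By semidefinite programming we find a feasible $U$ whose estimated excess $\lambda_0$ is within $\zeta/4$ of the estimated maximum. Return its test $K$ and $\lambda=\lambda_0+\zeta/2$. Every test has excess at most $\lambda$, and $K$ has excess at least $\lambda-\zeta$. Since the zero operator is a test, $\lambda\ge0$.
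\end{proof}

\end{document}
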